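\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Top}{\operatorname{top}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

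\title[Strong indistinguishability of heavy clusters]{Heavy clusters of insertion-tolerant percolation are strongly indistinguishable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every invariant insertion-tolerant bond percolation has indistinguishable heavy clusters. This answers in full a question of Lyons and Schramm (1999), which Tang (2019) settled for Bernoulli percolation. The symmetry group may be any group of automorphisms of a connected locally finite graph, so we also obtain the relative indistinguishability theorem for subgroups expected by Hutchcroft and Pan. The result comes from a Poincar\'e inequality, which moreover gives strong indistinguishability in the sense of Martineau. As an application, long-range order forces an ergodic insertion-tolerant percolation to have a unique heavy cluster. An example shows that it does not force a unique infinite cluster.
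\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite graph and let $\Gamma$ be a subgroup of $\Aut(G)$. Consider a bond percolation $(\PP,\omega)$ on $G$ that is $\Gamma$-invariant and insertion tolerant. Lyons and Schramm \cite{LS} proved that if $\Gamma$ is closed, transitive and unimodular, then no $\Gamma$-invariant property can tell two infinite clusters of $\omega$ apart.

Without unimodularity one has to weigh the vertices. There is a function $m:V\to(0,\infty)$, unique up to a constant factor, with
\begin{equation}\label{eq:m}
\frac{m(x)}{m(y)}=\frac{|\Gamma_xy|}{|\Gamma_yx|}\qquad(x,y\in V),
\end{equation}
where $\Gamma_x$ is the stabilizer of $x$. For closed $\Gamma$ it is the Haar measure of $\Gamma_x$. We call a set $C\subset V$ \textbf{heavy} if
\[
\sum_{x\in C\cap\Gamma v}m(x)=\infty\quad\text{for some orbit }\Gamma v,
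\]
and \textbf{light} otherwise. For quasi-transitive $\Gamma$ this is the usual condition $\sum_{x\in C}m(x)=\infty$ of \cite{HPS}. If $\Gamma$ is also unimodular, then heavy just means infinite.

Lyons and Schramm observed that light clusters can be distinguished, and asked whether the heavy clusters of an insertion-tolerant percolation are indistinguishable \cite[Question 3.17]{LS}. Tang \cite[Theorem 1.1]{Tang} proved that they are for Bernoulli percolation when $\Gamma$ is closed and quasi-transitive. His proof needs the heavy clusters to be transient for a weighted random walk. He derives this from a theorem of Tim\'ar \cite{Timar}, which uses deletion tolerance, and a theorem of H\"aggstr\"om, Peres and Schonmann \cite{HPS} on Bernoulli percolation. He leaves the general case open, even for processes that are both insertion and deletion tolerant \cite[Section 7]{Tang}. More recently, El Alami, Pete and Tim\'ar \cite{EPT} gave a form of the Lyons--Schramm argument that needs no transience, and applied it to several models on Cayley graphs.

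We answer the question, with no assumption on the group. Precise definitions are in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Let $G$ be an infinite, connected, locally finite graph and let $\Gamma$ be any subgroup of $\Aut(G)$. The heavy clusters of every $\Gamma$-invariant insertion-tolerant bond percolation on $G$ are indistinguishable by $\Gamma$-invariant properties.
\end{theorem}

For example, let $G$ be a Cayley graph and let $\Gamma$ be a subgroup of the underlying group. Then the clusters that have infinite intersection with $\Gamma$ are indistinguishable by $\Gamma$-invariant properties. Hutchcroft and Pan \cite[Section 1.1]{HP} expected such a relative theorem to hold. Theorem \ref{thm:main} also covers all the infinite clusters that it can: when the orbits are infinite, infinite light clusters are distinguishable whenever they exist (Proposition \ref{prop:light}).

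We deduce Theorem \ref{thm:main} from an inequality. Fix a set $\cO$ of representatives of the orbits of $\Gamma$, and numbers $a_o>0$, $o\in\cO$, that sum to $1$. A measurable function $f:V\times\{0,1\}^E\to\mathbb R$ is \textbf{invariant} if $f(\gamma x,\gamma\omega)=f(x,\omega)$ a.s.\ for each $\gamma\in\Gamma$ and $x\in V$. We write $f_x=f(x,\omega)$ and define the energy of $f$ along open edges by
\[
\cD(f):=\sum_{o\in\cO}\frac{a_o}{\deg o}\sum_{y\sim o}\EE\big[\one_{\{oy\in\omega\}}(f_o-f_y)^2\big].
\]
Let $C(x)$ denote the cluster of $x$.

\begin{theorem}\label{thm:poincare}
In the setting of Theorem \ref{thm:main}, let $x,y\in V$. There is a measurable function $\psi:\{0,1\}^E\to[0,\infty)$, a.s.\ positive on the event that $C(x)$ and $C(y)$ are both heavy, such that
\[
\EE\big[\psi(\omega)\,(f_x-f_y)^2\big]\le\cD(f)
\]
for every bounded invariant function $f$.
\end{theorem}

Since $\psi$ does not depend on $f$, the theorem also controls properties that are only approximately constant on clusters. This gives \emph{strong indistinguishability}, a notion introduced by Martineau \cite{Mar}.

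\begin{corollary}\label{cor:strong}
In the setting of Theorem \ref{thm:main}, let $f^1,f^2,\dots$ be invariant functions with values in $\{0,1\}$. Suppose that
$\PP[uv\in\omega,\ C(u)\text{ is heavy},\ f^n_u\ne f^n_v]\to0$ for every edge $uv$. Then for all $x,y\in V$,
\[
\PP\big[C(x)\text{ and }C(y)\text{ are heavy},\ f^n_x\neq f^n_y\big]\to0 .
\]
\end{corollary}

On Cayley graphs, strong indistinguishability was known for Bernoulli percolation, and for factors of i.i.d.\ whose infinite clusters are indistinguishable and non-hyperfinite. These results rest on the work of Chifan and Ioana \cite{CI}; see \cite{Mar,CMP}. For general insertion-tolerant processes, Corollary \ref{cor:strong} appears to be new even on Cayley graphs.

Our application concerns connectivity decay. Let $N$ be the number of heavy clusters, and write $x\leftrightarrow y$ if $C(x)=C(y)$.

\begin{theorem}\label{thm:decay}
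In the setting of Theorem \ref{thm:main}, suppose that the orbits of $\Gamma$ are infinite. Then for every $x\in V$,
\[
\inf_{\gamma\in\Gamma}\PP[x\leftrightarrow\gamma x,\ N\neq1]=0 .
\]
In particular, if $\PP$ is $\Gamma$-ergodic and $\inf_{\gamma}\PP[x\leftrightarrow\gamma x]>0$, then there is a.s.\ exactly one heavy cluster.
\end{theorem}

This extends \cite[Theorem 4.1]{LS} and \cite[Theorem 1.3]{Tang}. (For the latter, recall that heavy and light infinite clusters do not coexist in Bernoulli percolation \cite{HPS}.) For subgroups acting on Cayley graphs, Hutchcroft and Pan \cite[Section 1.1]{HP} obtained uniqueness from long-range order under insertion and deletion tolerance, and suggested that insertion tolerance should suffice. Unlike in \cite{LS} and \cite{Tang}, one cannot count infinite clusters in place of heavy ones.

\begin{proposition}\label{prop:example}
There is a transitive graph $G$ with an $\Aut(G)$-invariant, ergodic, insertion and deletion tolerant bond percolation that satisfies $\inf_{x,y}\PP[x\leftrightarrow y]\ge1/2$ and a.s.\ has infinitely many infinite clusters.
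\end{proposition}

Our proof uses neither random walks nor pivotal edges. We choose a sparse random set of edges $\eta$ and freeze the configuration outside it. When $N=\infty$, the frozen open edges still contain a nonamenable graph that covers most of the heavy clusters. We then take the polar decomposition of the discrete gradient in the coordinates of $\eta$. It turns the part of $f$ that is sensitive to these coordinates into square-summable functions on $V$, to which Cheeger's inequality applies. The rest of $f$ does not change when we open a path inside $\eta$ to join two clusters.

Relative spectral gap is also the mechanism in \cite{CI}, and the idea of playing a closed derivation against nonamenability is taken from Peterson \cite{Pet}. Lemma \ref{lem:polar} is an elementary relative of the theorems of Hayes \cite{Hayes} and Seward \cite{Sew} on Koopman representations and entropy.

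Section \ref{sec:prelim} fixes notation, and Section \ref{sec:mtp} collects consequences of mass transport. Section \ref{sec:heavy} finds the nonamenable subgraph, and Section \ref{sec:polar} contains the Hilbert space argument. The main theorems are proved in Section \ref{sec:proofs}. Section \ref{sec:examples} treats light clusters and the example, and ends with two questions.

\section{Preliminary}\label{sec:prelim}

We write the proofs for simple graphs; parallel edges affect only the notation. A configuration $\omega\in\{0,1\}^E$ is identified with its set of open edges, and a cluster is viewed both as a set of vertices and as a graph with its open edges. We write $d_\omega$ for the graph distance in $\omega$, and $B_\omega(x,r)$ and $B_G(x,r)$ for balls in $\omega$ and in $G$. For a function $u$ and a set $A$, put $u(A)=\sum_{x\in A}u(x)$.

The function $m$ in \eqref{eq:m} exists for every subgroup $\Gamma$ \cite[Section 8.2]{LP}. The right side of \eqref{eq:m} is $\Gamma$-invariant, so there is a homomorphism $\Delta:\Gamma\to(0,\infty)$ with $m(\gamma x)=\Delta(\gamma)m(x)$. Since $G$ is connected and locally finite, either all orbits are finite or all are infinite. In the first case there are no heavy sets.

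\begin{definition}
A \textbf{$\Gamma$-invariant property} is a measurable $\Gamma$-invariant set $\cA\subset V\times\{0,1\}^E$ such that $(x,\omega)\in\cA$ implies $(y,\omega)\in\cA$ for all $y\in C(x)$. In that case we say that $C(x)$ has the property $\cA$. The heavy clusters are \textbf{indistinguishable} if for every such $\cA$, a.s.\ either all heavy clusters have $\cA$ or none does. The same definition applies to other classes of clusters.
\end{definition}

\begin{definition}
For finite $F\subset E$ let $\Pi_F\omega=\omega\cup F$, and write $\Pi_e=\Pi_{\{e\}}$. The percolation is \textbf{insertion tolerant} if $\PP[\Pi_eA]>0$ for every edge $e$ and every event $A$ with $\PP[A]>0$. \textbf{Deletion tolerance} is defined in the same way with $\omega\setminus\{e\}$.
\end{definition}

From now on $(\PP,\omega)$ is $\Gamma$-invariant and insertion tolerant. If $Z$ is a null set, then so is $\Pi_e^{-1}Z$, because its image under $\Pi_e$ lies in $Z$. By iteration:
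\begin{equation}\label{eq:ac}
\text{\emph{whatever holds for $\omega$ a.s.\ holds a.s.\ for $\omega\cup F$, for all finite $F\subset E$.}}
\end{equation}
The next lemma is standard; compare \cite{NS} and \cite[Section 3]{LS}.

\begin{lemma}\label{lem:basic}
Suppose that the orbits of $\Gamma$ are infinite.
\begin{enumerate}
\item[(a)] A random finite set $S\subset V$ with $\Gamma$-invariant law is a.s.\ empty.
\item[(b)] If $A$ is a $\Gamma$-invariant event and $F\subset E$ is finite, then $\one_A(\omega\cup F)=\one_A(\omega)$ a.s.
\item[(c)] $N\in\{0,1,\infty\}$ a.s.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The numbers $\PP[v\in S,\ |S|\le k]$ are constant on each orbit and sum to at most $k$, so they vanish.

(b) Choose cylinder events $A_n$ with $\PP[A\triangle A_n]\le2^{-n}$. After translating $A_n$ by a suitable element of $\Gamma$, we may assume that it does not depend on the edges in $F$. Now $\one_{A_n}\to\one_A$ a.s.\ at $\omega$, and by \eqref{eq:ac} also at $\omega\cup F$.

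(c) By (b), a.s.\ $N(\omega\cup F)=N(\omega)$ for all finite $F$. Opening $F$ merges finitely many clusters, and a finite union of light sets is light. So if $2\le N<\infty$, opening a path between two heavy clusters would decrease $N$.
\end{proof}

\section{The Tilted Mass Transport Principle}\label{sec:mtp}

Extend $a$ to $V$ so that it is constant on orbits, and put
\[
w(x):=a_xm(x),\qquad c(xy):=\min\Big\{\frac{w(x)}{\deg x},\frac{w(y)}{\deg y}\Big\}\quad(xy\in E).
\]
Both $w$ and $c$ are multiplied by $\Delta(\gamma)$ under $\gamma$, and $\sum_{y\sim x}c(xy)\le w(x)$. Let $\rho$ be a random element of $\cO$ with law $a$, independent of everything else.

All random objects below are functions of some random element $X$ with $\Gamma$-invariant law, which consists of $\omega$ and auxiliary randomness. A random function $\Phi:V^2\to[0,\infty]$ is \textbf{covariant} if $\Phi(\gamma x,\gamma y;\gamma X)=\Delta(\gamma)\Phi(x,y;X)$ a.s.\ for each $\gamma,x,y$. We use the same word for functions of one vertex. We think of $\Phi(x,y)$ as mass sent from $x$ to $y$. The following is the tilted mass transport principle of \cite{BLPS,Hut}, with countably many orbits allowed.

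\begin{proposition}\label{prop:mtp}
If $\Phi$ is covariant, then
\[
\EE\Big[\frac1{w(\rho)}\sum_{y\in V}\Phi(\rho,y)\Big]=\EE\Big[\frac1{w(\rho)}\sum_{y\in V}\Phi(y,\rho)\Big].
\]
In particular, if each vertex $x$ sends total mass at most $w(x)$, then a.s.\ every vertex receives finite mass.
\end{proposition}

\begin{proof}
By \cite[Theorem 8.7]{LP}, every diagonally invariant $\phi:V^2\to[0,\infty]$ satisfies
\[
\sum_{y\in\Gamma o'}\phi(o,y)=\sum_{y\in\Gamma o}\phi(y,o')\frac{m(y)}{m(o')}\qquad(o,o'\in V).
\]
Take $\phi(x,y)=\EE[\Phi(x,y)]/m(x)$ and sum over $o,o'\in\cO$. The last claim follows because every $a_o$ is positive.
\end{proof}

\begin{lemma}\label{lem:average}
Let $\mathcal K$ be a random family of disjoint finite sets of vertices that depends equivariantly on $X$, and let $u,v\ge0$ be covariant. If $u(K)\le v(K)$ for all $K\in\mathcal K$, then
\[
\EE\big[u(\rho)/w(\rho);\ \rho\in{\textstyle\bigcup}\mathcal K\big]\le\EE\big[v(\rho)/w(\rho);\ \rho\in{\textstyle\bigcup}\mathcal K\big].
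\]
\end{lemma}

\begin{proof}
Send mass $u(x)w(y)/w(K)$ from $x$ to $y$ whenever $x,y\in K\in\mathcal K$. By Proposition \ref{prop:mtp}, the left side equals $\EE[u(K_\rho)/w(K_\rho);\rho\in\bigcup\mathcal K]$, where $K_\rho$ is the set containing $\rho$. The same holds for $v$.
\end{proof}

\begin{lemma}\label{lem:pocket}
Let $S=S(\omega)\subset V$ depend equivariantly on $\omega$. A.s.\ the following holds for every cluster $C$ that meets $S$. If $K\subset C$ contains finitely many points of $S$ and is joined to $C\setminus K$ by finitely many open edges, then $w(K)<\infty$.
\end{lemma}

\begin{proof}
Each $x$ whose cluster meets $S$ divides mass $w(x)$ equally among the $d_\omega$-nearest points of $S$. Let $Z$ consist of $K\cap S$ and the vertices of $C\setminus K$ that have an open edge to $K$. This set is finite. A shortest open path from $x\in K$ to $S$ passes through some $z\in Z$, and ends at a point of $S$ nearest to $z$. So all the mass from $K$ goes to a finite set, and it is finite by Proposition \ref{prop:mtp}.
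\end{proof}

For $t>0$ let $V_t:=\{x:w(x)>t\}$. Call $A\subset V$ \textbf{tall} if $A\cap V_t$ is infinite for some $t>0$. Tallness is preserved by $\Gamma$. If $A$ is nonempty and not tall, then $w$ attains its maximum over $A$ on a finite nonempty set, which we denote by $\Top(A)$.

\begin{lemma}\label{lem:tall}
A.s., for every cluster $C$ the following are equivalent: $C$ is heavy; $w(C)=\infty$; $C$ is tall.
\end{lemma}

\begin{proof}
Heavy sets and tall sets have infinite $w$-weight. Apply Lemma \ref{lem:pocket} with $K=C$ and with $S$ the union of the tops of the clusters that are not tall. It shows that these clusters have finite $w$-weight. Next fix an orbit $O$, and let $S$ be the union of the sets $\Top(C\cap O)$ over all light clusters $C$ that meet $O$. The lemma shows that these clusters have finite $w$-weight too, and there are only countably many orbits.
\end{proof}

\section{Some Properties of Heavy Percolation Clusters}\label{sec:heavy}

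Let $\kappa_r(x)=\kappa_r(x,\omega)$ be the number of tall components of $C(x)\setminus B_\omega(x,r)$. Removing a finite set from a tall connected graph leaves finitely many components, one of which is tall. Hence, as $r\to\infty$, $\kappa_r(x)$ increases to a limit $\kappa(C(x))$. This limit is the supremum, over finite sets $D$, of the number of tall components of $C(x)\setminus D$.

The first lemma adapts the argument by which isolated ends are excluded in \cite[Section 3]{LS}. It uses no deletion of edges.

\begin{lemma}\label{lem:ends}
A.s.\ on $\{N=\infty\}$, every heavy cluster $C$ has $\kappa(C)\ge3$.
\end{lemma}

\begin{proof}
Put $S_r(\omega):=\{x:\kappa_r(x,\omega)\ge4\}$. By \eqref{eq:ac}, a.s.\ the conclusion of Lemma \ref{lem:pocket} holds for the configuration $\omega\cup F$ and the set $S_r(\omega\cup F)$, for all $r$ and all finite $F$. Fix such an $\omega$ that also satisfies Lemma \ref{lem:tall}. Suppose that $N=\infty$ and that $C$ is a heavy cluster with $\kappa(C)\le2$.

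Choose a finite connected set of edges $F$ that touches $C$ and three other heavy clusters. Let $\omega'=\omega\cup F$, and let $C'$ be the cluster of $\omega'$ containing $C$. Take an endpoint $z$ of an edge of $F$, and take $r$ so large that $B_{\omega'}(z,r)$ contains all endpoints of edges of $F$. Each of the four heavy clusters contains a tall component of $C'\setminus B_{\omega'}(z,r)$. Thus $C'$ meets $S_r(\omega')$.

Let $D\subset C$ be a finite set, connected in $\omega$, that contains every vertex of $C$ touched by $F$. If $x\in C$ and $d_\omega(x,D)>r$, then $B_{\omega'}(x,r)=B_\omega(x,r)$; call this ball $B$. The components of $C'\setminus B$ in $\omega'$ are those of $C\setminus B$ in $\omega$, except that the one containing $D$ is enlarged by $C'\setminus C$. So $\kappa_r(x,\omega')\le\kappa(C)+1\le3$.

It follows that $C\cap S_r(\omega')$ is finite. But $w(C)=\infty$, and only edges of $F$ join $C$ to $C'\setminus C$ in $\omega'$. This contradicts Lemma \ref{lem:pocket}.
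\end{proof}

Next we show that heavy clusters cannot be cut into finite pieces by removing few edges. Chen, Terlov and Tserunyan \cite{CTT} proved that measure-class-preserving graphs with three nonvanishing ends are nonamenable, and the proposition below is a form of their result. See also \cite{BCRTT,TT}, and the relative Burton--Keane theorem of \cite{HP}. We give a direct proof, which runs the counting argument of Burton and Keane \cite{BK} in each set $V_t$ and integrates over $t$.

\begin{proposition}\label{prop:robust}
Let $\omega_n\subset\omega$ be random subconfigurations such that each pair $(\omega,\omega_n)$ has $\Gamma$-invariant law and $\PP[e\in\omega\setminus\omega_n]\to0$ for every edge $e$. Let $C_n(x)$ be the cluster of $x$ in $\omega_n$. Then for every $x\in V$,
\[
\PP\big[N=\infty,\ C(x)\text{ is heavy},\ |C_n(x)|<\infty\big]\to0 .
\]
\end{proposition}

\begin{proof}
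By Lemma \ref{lem:ends} and invariance, it suffices to prove for each $r$ and each $o\in\cO$ that
\begin{equation}\label{eq:goal}
\PP[\kappa_r(o)\ge3,\ |C_n(o)|<\infty]\to0 .
\end{equation}
Fix $r$ and write $B(x)=B_\omega(x,r)$. Give the vertices independent uniform labels, and let $M$ be the set of $x$ whose label is the smallest in $B_G(x,2r)$. The balls $B(x)$, $x\in M$, are disjoint, and $\PP[x\in M]>0$ for every $x$.

A \emph{$t$-branch} at $x$ is a component of $C(x)\setminus B(x)$ that has infinite intersection with $V_t$. Let $T_t$ be the set of $x\in M\cap V_t$ at which there are at least three $t$-branches, and put
\[
\tau(x):=\Leb\{t>0:x\in T_t\}\le w(x).
\]
Translating the configuration and the labels by $\gamma$ while multiplying $t$ by $\Delta(\gamma)$ translates $T_t$ by $\gamma$. Therefore $\tau$, and the other integrals over $t$ below, are covariant. Note that $\tau(x)>0$ if and only if $x\in M$ and $\kappa_r(x)\ge3$.

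\smallskip
\emph{Step 1. A.s., for almost every $t$, every $t$-branch at every $x\in T_t$ meets $T_t$.}
Each $y\in V_t$ whose cluster meets $T_t$ divides unit mass equally among the $d_\omega$-nearest points of $T_t$. Let $\Phi_t(y,z)$ be the mass sent to $z$. Then $\Phi=\int_0^\infty\Phi_t\,dt$ is covariant and $\sum_z\Phi(y,z)\le w(y)$. By Proposition \ref{prop:mtp}, a.s.\ for almost every $t$ we have $\sum_y\Phi_t(y,z)<\infty$ for all $z$. Suppose that a $t$-branch at $x\in T_t$ misses $T_t$. Then its infinitely many vertices in $V_t$ send all their mass to points of $T_t$ that are nearest to some vertex of $B(x)$. There are only finitely many such points, so one of them receives infinite mass.

\smallskip
\emph{Step 2. Counting.}
Say that $x\in T_t$ is \emph{$t$-central} if at least three components of $C(x)\setminus B(x)$ meet $T_t\cap C_n(x)$. Put
\[
u_n(x):=\Leb\{t:x\in T_t,\ x\text{ is not $t$-central}\}.
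\]
Let $K$ be a finite cluster of $\omega_n$, and suppose that $A=K\cap T_t$ is nonempty. In the cluster of $\omega$ containing $K$, contract each ball $B(x)$, $x\in A$, to the point $x$. In the resulting graph choose a minimal tree containing $A$. Its leaves lie in $A$. Since the balls are disjoint and connected, every $t$-central point of $A$ has degree at least $3$ in this tree. A finite tree has at least as many leaves as vertices of degree at least $3$. So at least half of the points of $A$ are not $t$-central.

Integrating over $t$ gives $\tau(K)\le2u_n(K)$. By Lemma \ref{lem:average},
\begin{equation}\label{eq:count}
\EE\big[\tau(\rho)/w(\rho);\ |C_n(\rho)|<\infty\big]\le2\,\EE\big[u_n(\rho)/w(\rho)\big].
\end{equation}

\smallskip
\emph{Step 3. The limit.}
For $x\in T_t$ let $R(x,t)$ be the least $k$ such that three different $t$-branches at $x$ contain points of $T_t$ within $d_\omega$-distance $k$ of $x$. By Step 1 it is finite for almost every such $t$. If $R(x,t)\le k$ and $\omega_n=\omega$ on $B_G(x,k)$, then $x$ is $t$-central. Hence
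\[
\EE\Big[\frac{u_n(\rho)}{w(\rho)}\Big]\le
\EE\Big[\frac{\Leb\{t:\rho\in T_t,\ R(\rho,t)>k\}}{w(\rho)}\Big]
+\PP\big[\omega_n\ne\omega\text{ on }B_G(\rho,k)\big].
\]
Let $n\to\infty$ and then $k\to\infty$. By dominated convergence, both sides of \eqref{eq:count} tend to $0$. The law of $\tau(\rho)/w(\rho)$ does not depend on $n$, so $\PP[\tau(\rho)>0,\ |C_n(\rho)|<\infty]\to0$. Since $M$ and $\rho$ are independent of $(\omega,\omega_n)$, this gives \eqref{eq:goal}.
\end{proof}

We now introduce the extra randomness used in the main proof. Fix $\eps\in(0,1)$. Let $\eta\subset E$ be a Bernoulli$(\eps)$ bond percolation, and let $\zeta=(\zeta_k)_{k\ge1}$ be a sequence of Bernoulli$(1/2)$ site percolations. All of these are independent of each other and of $\omega$. The \textbf{frozen configuration} is
\[
\xi:=\omega\setminus\eta .
\]
Write $E_\xi(A,A')$ for the set of edges of $\xi$ between $A$ and $A'$. The next proof uses the pruning procedure of Benjamini, Lyons and Schramm \cite{BLS}.

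\begin{proposition}\label{prop:core}
For each $\eps\in(0,1)$ there is a set $H=H_\eps\subset V$, an equivariant function of $(\xi,\zeta)$, with the following properties.
\begin{enumerate}
\item[(a)] A.s., every $h\in\ell^2(V,w)$ satisfies
\[
\eps^2\sum_{x\in H}w(x)h(x)^2\le\sum_{x\in V}\ \sum_{y:\,xy\in\xi}c(xy)\big(h(x)-h(y)\big)^2 .
\]
\item[(b)] For every $x\in V$, $\ \PP[N=\infty,\ C(x)\text{ is heavy},\ x\notin H_\eps]\to0$ as $\eps\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H^0=V$. Given $H^{k-1}$, consider the finite components $A$ of the subgraph of $G$ induced on $\zeta_k\cap H^{k-1}$. Call $A$ a \emph{piece} of stage $k$ if
\[
c\big(E_\xi(A,H^{k-1}\setminus A)\big)<\eps\,w(A),
\]
and in that case say that the edges of $E_\xi(A,H^{k-1}\setminus A)$ are \emph{cut}. Remove all pieces of stage $k$ from $H^{k-1}$ to get $H^k$. Put $H=\bigcap_kH^k$.

(a) We claim that a.s.\ every finite $A\subset H$ satisfies
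\begin{equation}\label{eq:iso}
c\big(E_\xi(A,H\setminus A)\big)\ge\eps\,w(A).
\end{equation}
Both sides are additive over the components of $A$ in $G$, so we may take $A$ connected. For large $k$, the sets $H^{k-1}$ and $H$ agree on $A$ and its neighbors. For infinitely many $k$, the set $\zeta_k$ contains $A$ and none of its outside neighbors. If \eqref{eq:iso} failed, $A$ would be removed at such a stage. This proves the claim.

Cheeger's inequality now follows as usual. Let $h$ be finitely supported, and let $\sum'$ denote the sum over unoriented edges $xy\in\xi$ with both ends in $H$. Apply \eqref{eq:iso} to the sets $\{x\in H:h(x)^2>s\}$, integrate over $s>0$, and use Cauchy--Schwarz:
\[
\eps\sum_Hwh^2\le{\sum}'c(xy)\,|h(x)^2-h(y)^2|
\le\Big({\sum}'c(xy)(h(x)-h(y))^2\Big)^{1/2}\Big(2\sum_Hwh^2\Big)^{1/2}.
\]
This gives (a) for finitely supported $h$. Both sides of (a) are continuous on $\ell^2(V,w)$, so it holds in general.

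(b) Let $\omega_\eps$ be $\xi$ with the cut edges removed. An edge of $\xi$ that leaves a piece is cut, either at the stage of that piece or at the earlier stage at which its other endpoint was removed. So every $x\notin H$ has a finite cluster in $\omega_\eps$.

For $x$ in a piece $A$ of stage $k$ put $u(x)=c(E_\xi(\{x\},H^{k-1}\setminus A))$, and for $x\in H$ put $u(x)=0$. Then $u(A)\le\eps w(A)$ for every piece $A$. Lemma \ref{lem:average} gives $\EE[u(\rho)/w(\rho)]\le\eps$, and hence $\EE[u(x)]\le\eps\,m(x)$ for all $x$. If $xy$ is cut, then $u(x)+u(y)\ge c(xy)$. Therefore
\[
\PP[xy\in\omega\setminus\omega_\eps]\le\eps+\eps\,\frac{m(x)+m(y)}{c(xy)}\longrightarrow0\qquad(\eps\to0),
\]
and Proposition \ref{prop:robust} applies.
\end{proof}

\section{The Polar Decomposition of the Gradient}\label{sec:polar}

In this section $\eps$ is fixed. We work on the product space of the triples $(\omega,\eta,\zeta)$, on which $\Gamma$ acts preserving the measure. Define the following $\sigma$-fields, completed by null sets:
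\[
\cG:=\sigma(\xi,\eta,\zeta),\qquad
\cF_e:=\sigma\big(\xi,\eta,\zeta,(\omega(e'))_{e'\ne e}\big),\qquad
\cT:=\bigcap_{e\in E}\cF_e .
\]
Thus $\cG\subset\cT$, and the set $H$ is $\cG$-measurable. Informally, $\cT$ consists of the events that do not notice a change of $\omega$ at any single edge of $\eta$. For $\varphi\in L^2$ put $W_\gamma\varphi=\varphi\circ\gamma^{-1}$.

\begin{lemma}\label{lem:polar}
There are bounded linear operators $U_e:L^2\to L^2$, $e\in E$, such that $U_{\gamma e}W_\gamma=W_\gamma U_e$ for all $\gamma\in\Gamma$, and
\begin{equation}\label{eq:isometry}
\sum_{e\in E}\EE\big[\one_A(U_e\varphi)^2\big]=\EE\big[\one_A(\varphi-\EE[\varphi\mid\cT])^2\big]
\qquad(\varphi\in L^2,\ A\in\cG).
\end{equation}
\end{lemma}

\begin{proof}
Let $Q_e\varphi=\varphi-\EE[\varphi\mid\cF_e]$. Define an operator $\partial$ from $L^2$ to $\bigoplus_{e\in E}L^2$ by $\partial\varphi=(Q_e\varphi)_{e}$, on the domain $\{\varphi:\sum_e\|Q_e\varphi\|^2<\infty\}$. It is closed because each $Q_e$ is bounded. It is densely defined because its domain contains every $\varphi\in L^2$ that depends only on $\eta$, $\zeta$ and finitely many coordinates of $\omega$. Its kernel is $\bigcap_eL^2(\cF_e)=L^2(\cT)$.

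A closed densely defined operator between Hilbert spaces has a polar decomposition $\partial=U|\partial|$. Here $|\partial|=(\partial^*\partial)^{1/2}$, and $U$ is the unique partial isometry that satisfies this identity and has the same kernel as $\partial$ \cite[Section VIII.9]{RS}. Write $U\varphi=(U_e\varphi)_e$. Then
\begin{equation}\label{eq:U}
\sum_e\|U_e\varphi\|^2=\|\varphi-\EE[\varphi\mid\cT]\|^2 .
\end{equation}
By uniqueness, any unitaries $W$ of $L^2$ and $W'$ of $\bigoplus_eL^2$ with $W'\partial W^{-1}=\partial$ also satisfy $W'UW^{-1}=U$. We use this twice.

First, $Q_{\gamma e}W_\gamma=W_\gamma Q_e$. Take $W=W_\gamma$, and let $W'$ apply $W_\gamma$ to each coordinate and move coordinate $e$ to $\gamma e$. This gives $U_{\gamma e}W_\gamma=W_\gamma U_e$.

Second, for $A\in\cG$, multiplication by $2\cdot\one_A-1$ is a unitary that commutes with every $Q_e$. It therefore commutes with every $U_e$, so $U_e(\one_A\varphi)=\one_AU_e\varphi$. Applying \eqref{eq:U} to $\one_A\varphi$ gives \eqref{eq:isometry}.
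\end{proof}

The next proposition is the key estimate. It says that on $H$, a function of small energy is close to being $\cT$-measurable.

\begin{proposition}\label{prop:gap}
Let $f$ be a bounded invariant function and put $g_x=\EE[f_x\mid\cT]$. Then for every $x\in V$,
\[
\EE\big[\one_{\{x\in H\}}(f_x-g_x)^2\big]\le\frac{\cD(f)}{\eps^2a_x}.
\]
\end{proposition}

\begin{proof}
For $z,x\in V$ define
\[
h_z(x):=\Big(\frac12\sum_{e\ni z}(U_ef_x)^2\Big)^{1/2}.
\]
Every edge has two endpoints. Together with the triangle inequality and the linearity of $U_e$, this gives
\begin{equation}\label{eq:h}
\sum_zh_z(x)^2=\sum_e(U_ef_x)^2,\qquad
\sum_z\big(h_z(x)-h_z(y)\big)^2\le\sum_e\big(U_e(f_x-f_y)\big)^2 .
\end{equation}
Invariance of $f$ means that $W_\gamma f_x=f_{\gamma x}$, so $h_{\gamma z}(\gamma x)=W_\gamma h_z(x)$ by Lemma \ref{lem:polar}. The three transports used below are therefore covariant.

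Proposition \ref{prop:mtp} for $\Phi(z,x)=w(x)h_z(x)^2$, together with \eqref{eq:h} and \eqref{eq:isometry}, gives
\[
\EE\Big[\frac1{w(\rho)}\sum_xw(x)h_\rho(x)^2\Big]=\EE\Big[\sum_zh_z(\rho)^2\Big]=\EE\big[(f_\rho-g_\rho)^2\big]<\infty .
\]
So $h_\rho\in\ell^2(V,w)$ a.s., and Proposition \ref{prop:core}(a) applies to it. Divide that inequality by $w(\rho)$ and take expectations. Then apply Proposition \ref{prop:mtp} to the two sides, with
\[
\Phi(z,x)=\one_{\{x\in H\}}w(x)h_z(x)^2
\qquad\text{and}\qquad
\Phi(z,x)=\sum_{y:\,xy\in\xi}c(xy)\big(h_z(x)-h_z(y)\big)^2
\]
respectively. The result is
\begin{equation}\label{eq:transported}
\eps^2\,\EE\Big[\one_{\{\rho\in H\}}\sum_zh_z(\rho)^2\Big]
\le\EE\Big[\sum_{y\sim\rho}\frac{c(\rho y)}{w(\rho)}\one_{\{\rho y\in\xi\}}\sum_z\big(h_z(\rho)-h_z(y)\big)^2\Big].
\end{equation}

For fixed $o$ and $y$, the events $\{o\in H\}$ and $\{oy\in\xi\}$ belong to $\cG$. By \eqref{eq:h} and \eqref{eq:isometry}, the left side of \eqref{eq:transported} equals $\eps^2\,\EE[\one_{\{\rho\in H\}}(f_\rho-g_\rho)^2]$. For the same reason, and because subtracting a conditional expectation does not increase the $L^2$ norm, the right side is at most
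\[
\EE\Big[\sum_{y\sim\rho}\frac{c(\rho y)}{w(\rho)}\one_{\{\rho y\in\xi\}}(f_\rho-f_y)^2\Big]\le\cD(f).
\]
Finally, $\EE[\one_{\{x\in H\}}(f_x-g_x)^2]$ is constant on each orbit, and $\rho$ lies in the orbit of $x$ with probability $a_x$.
\end{proof}

\begin{lemma}\label{lem:open}
For finite $F\subset E$, the conditional probability $\pi_F:=\PP[F\subset\omega\mid\cT]$ is a.s.\ positive on the event $\{F\subset\omega\cup\eta\}$.
\end{lemma}

\begin{proof}
Let $\Pi_e$ act on triples by $(\omega,\eta,\zeta)\mapsto(\omega\cup\{e\},\eta,\zeta)$. By \eqref{eq:ac} and Fubini's theorem, preimages of null sets under $\Pi_e$ are null. Since $\omega\cup\eta=\xi\cup\eta$, the event
\[
A:=\{\pi_F=0\}\cap\{F\subset\omega\cup\eta\}
\]
belongs to $\cT$. Moreover $\PP[A\cap\{F\subset\omega\}]=\EE[\one_A\pi_F]=0$.

Let $e\in F$. Up to a null set, $A$ is determined by $\xi,\eta,\zeta$ and $(\omega(e'))_{e'\ne e}$. On the event $\{e\in\omega\cup\eta\}$, which contains $A$, the map $\Pi_e$ changes none of these variables. So $A\subset\Pi_e^{-1}A$ up to a null set. Iterating over $e\in F$ shows that, up to a null set,
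\[
A\subset\Pi_F^{-1}A=\Pi_F^{-1}\big(A\cap\{F\subset\omega\}\big).
\]
The set on the right is null, and hence so is $A$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:poincare}]
We may assume that the orbits are infinite, since otherwise no cluster is heavy. Call a measurable function $\psi:\{0,1\}^E\to[0,1]$ \emph{admissible} if there is $L<\infty$ such that $\EE[\psi\,(f_x-f_y)^2]\le L\,\cD(f)$ for all bounded invariant $f$. Countably many admissible functions can be summed with small positive coefficients to give an admissible function with $L=1$. So it suffices to find countably many admissible functions such that a.s., whenever $C(x)$ and $C(y)$ are heavy, one of them is positive. Below, $\|\cdot\|$ is the $L^2$ norm.

For each edge $uv$, invariance gives $\EE[\one_{\{uv\in\omega\}}(f_u-f_v)^2]\le(\deg u/a_u)\cD(f)$. Thus for each path $F$ in $G$ from $x$ to $y$ there is a constant $L_F$ with
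\begin{equation}\label{eq:path}
\big\|\one_{\{F\subset\omega\}}(f_x-f_y)\big\|\le L_F\,\cD(f)^{1/2}.
\end{equation}
So the functions $\one_{\{F\subset\omega\}}$ are admissible, and one of them is positive when $x\leftrightarrow y$. By Lemma \ref{lem:basic}(c), it remains to deal with the event
\[
A:=\{N=\infty,\ C(x)\text{ and }C(y)\text{ are heavy}\}.
\]

Fix one path $F$ from $x$ to $y$. For $\eps\in(0,1)$ use the notation of Section \ref{sec:polar}, and put
\[
J_\eps:=\one_{\{x,y\in H_\eps\}},\qquad\psi_\eps:=\EE[J_\eps\pi_F\mid\omega].
\]

We first check that $\psi_\eps$ is admissible. Let $\delta:=\|J_\eps(f_x-g_x)\|+\|J_\eps(f_y-g_y)\|$. By Proposition \ref{prop:gap},
\[
\delta\le\eps^{-1}\big(a_x^{-1/2}+a_y^{-1/2}\big)\cD(f)^{1/2}.
\]
Since $J_\eps$, $g_x$ and $g_y$ are $\cT$-measurable, we have
\begin{align*}
\EE\big[\psi_\eps\,(f_x-f_y)^2\big]^{1/2}
&=\big\|J_\eps\sqrt{\pi_F}\,(f_x-f_y)\big\|
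\le\delta+\big\|J_\eps\sqrt{\pi_F}\,(g_x-g_y)\big\|\\
&=\delta+\big\|J_\eps\one_{\{F\subset\omega\}}(g_x-g_y)\big\|
\le2\delta+\big\|\one_{\{F\subset\omega\}}(f_x-f_y)\big\|.
\end{align*}
By \eqref{eq:path}, $\psi_\eps$ is admissible.

We now check positivity. Let $Z_\eps=\{\psi_\eps=0\}$, an event determined by $\omega$. Then $\EE[\one_{Z_\eps}J_\eps\pi_F]=0$, so Lemma \ref{lem:open} gives
\[
\PP\big[Z_\eps,\ J_\eps=1,\ F\subset\omega\cup\eta\big]=0 .
\]
Given $\omega$, the variable $J_\eps$ depends only on $\eta\cap\omega$ and $\zeta$, because $H_\eps$ is a function of $(\xi,\zeta)$. Given $\omega$, the event $\{F\subset\omega\cup\eta\}$ depends only on $\eta\setminus\omega$ and has probability at least $\eps^{|F|}$. The two are thus conditionally independent, and it follows that $\PP[Z_\eps,\ J_\eps=1]=0$. Hence
\[
\PP[A\cap Z_\eps]\le\PP[A,\ J_\eps=0]\longrightarrow0\qquad(\eps\to0)
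\]
by Proposition \ref{prop:core}(b). So a.s.\ on $A$, one of the functions $\psi_{1/n}$, $n\ge2$, is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\cA$ is a $\Gamma$-invariant property, then $f=\one_\cA$ has $\cD(f)=0$. By Theorem \ref{thm:poincare}, a.s.\ $f_x=f_y$ for all $x,y$ in heavy clusters.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:strong}]
We may replace $f^n_v$ by $0$ when $C(v)$ is light. Then $\cD(f^n)\to0$ by dominated convergence. Let $A$ be the event that $C(x)$ and $C(y)$ are heavy. For $s>0$, Theorem \ref{thm:poincare} gives
\[
\PP[A,\ f_x^n\ne f_y^n]\le\PP[A,\ \psi<s]+\cD(f^n)/s .
\]
Let $n\to\infty$ and then $s\to0$.
\end{proof}

Positive-definite functions were used by Ioana, Kechris and Tsankov \cite{IKT} to pass from indistinguishability to connectivity decay on Cayley graphs. The next proof follows their idea.

\begin{proof}[Proof of Theorem \ref{thm:decay}]
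Consider the Hilbert space of measurable functions $f(v,\omega)$ that are constant on clusters and satisfy $\|f\|^2:=\EE\sum_Cf(C,\omega)^2<\infty$. The sum runs over the clusters $C$ of $\omega$, each counted once. The group $\Gamma$ acts on this space by unitaries. The vectors $\chi_u(v,\omega):=\one_{\{u\leftrightarrow v,\,N\ne1\}}$ satisfy
\[
\gamma\chi_u=\chi_{\gamma u},\qquad\langle\chi_u,\chi_{u'}\rangle=\PP[u\leftrightarrow u',\ N\ne1].
\]
Let $f$ be the unique vector of least norm in the closed convex hull of $\{\chi_{\gamma x}:\gamma\in\Gamma\}$. It is invariant, it is nonnegative, and it vanishes on $\{N=1\}$. Also $\langle f,\chi_x\rangle\ge\inf_\gamma\PP[x\leftrightarrow\gamma x,\ N\ne1]$. So it suffices to show that $f=0$.

By Theorem \ref{thm:poincare} applied to $f/(1+f)$, a.s.\ $f$ takes the same value on all heavy clusters. On $\{N=\infty\}$ this value is $0$, by square summability. By Lemma \ref{lem:basic}(c), $f$ therefore vanishes on all heavy clusters a.s. Whenever $f(\cdot,\omega)$ is not identically zero, it attains its maximum on finitely many clusters. These are light, so by Lemma \ref{lem:tall} the union $S$ of their tops is finite and nonempty. Put $S=\emptyset$ when $f(\cdot,\omega)\equiv0$. The law of $S$ is invariant, so $S=\emptyset$ a.s.\ by Lemma \ref{lem:basic}(a). Thus $f=0$.
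\end{proof}

Allowing arbitrary groups has a consequence even in the quasi-transitive setting of \cite{Tang}. A \emph{level} is a maximal set on which $m$ is constant, and $\Gamma^0:=\ker\Delta$ is the subgroup that preserves every level. A $\Gamma^0$-invariant property may refer to a particular level. The first assertion below removes deletion tolerance from a result of Tim\'ar \cite[Section 5]{Timar}.

\begin{corollary}\label{cor:levels}
Suppose that $\Gamma$ is quasi-transitive. A.s.\ on $\{N=\infty\}$, every heavy cluster contains an infinite connected subgraph that lies in finitely many levels. Moreover, the $\Gamma$-heavy clusters are indistinguishable by $\Gamma^0$-invariant properties.
\end{corollary}

\begin{proof}
The ratios $m(y)/m(x)$ for $x\sim y$ take finitely many values. They generate a subgroup of $(0,\infty)$, which we identify with $\Z^d$ for some $d\ge0$. Normalize $m$ to equal $1$ at some vertex. Then $m$ becomes a map $V\to\Z^d$, and each $\gamma\in\Gamma$ acts on its values by a translation.

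Partition $\Z^d$ into cubes of side $n$ with an independent uniform offset. Let $\omega_n$ consist of the edges of $\omega$ whose two endpoints are mapped into the same cube. Proposition \ref{prop:robust} applies. It shows that a.s.\ on $\{N=\infty\}$, each heavy cluster contains an infinite cluster of some $\omega_n$. This is the first assertion.

Two vertices in the same level and the same $\Gamma$-orbit are in the same $\Gamma^0$-orbit. So each level is a finite union of $\Gamma^0$-orbits, and on $\{N=\infty\}$ every $\Gamma$-heavy cluster meets some $\Gamma^0$-orbit in an infinite set. Since $\Gamma^0$ contains all vertex stabilizers, it has the same weight function $m$, which is constant on its orbits. These clusters are therefore $\Gamma^0$-heavy, and Theorem \ref{thm:main} for $\Gamma^0$ applies. On $\{N\le1\}$ there is nothing to prove.
\end{proof}

\section{Examples and questions}\label{sec:examples}

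\subsection{Light clusters}
Lyons and Schramm \cite{LS} noted that light clusters can be distinguished. The following shows that this happens for every insertion-tolerant process that has them.

\begin{proposition}\label{prop:light}
Suppose that the orbits of $\Gamma$ are infinite and that with positive probability there is an infinite light cluster. Then the infinite light clusters are not indistinguishable. Consequently, the infinite clusters are indistinguishable if and only if a.s.\ all of them are heavy.
\end{proposition}

\begin{proof}
For a light cluster $C$, let $n_r(C,\omega)$ be the number of edges of $\omega$ with both ends within $G$-distance $r$ of $\Top(C)$. Suppose that the infinite light clusters are indistinguishable. Then a.s.\ $n_r(\cdot,\omega)$ takes a common value $n_r(\omega)$ on all of them; put $n_r(\omega)=-1$ if there are none. By \eqref{eq:ac} the same holds for $\omega\cup\{e\}$. By Lemma \ref{lem:basic}(b), a.s.\ $n_r(\omega\cup\{e\})=n_r(\omega)$ for all $r$ and $e$.

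If there is an infinite light cluster, then a.s.\ there are infinitely many, by Lemma \ref{lem:basic}(a) applied to the union of their tops. So there are a closed edge $e$ and an infinite light cluster $C$ that contains neither end of $e$. Then $C$ is also a cluster of $\omega\cup\{e\}$, and $n_r(C,\omega\cup\{e\})=n_r(C,\omega)+1$ for large $r$. This is a contradiction. The last assertion now follows from Theorem \ref{thm:main}.
\end{proof}

\subsection{Long-range order with infinitely many infinite clusters}
The use of summable probabilities along random rays below is borrowed from an example of Lyons, recorded in \cite[Section 5]{Tang}.

\begin{proof}[Proof of Proposition \ref{prop:example}]
Fix an end of the $3$-regular tree, so that each vertex has one parent and two children. Joining each vertex to its grandparent gives the grandparent graph $G_0$, whose automorphisms are the tree automorphisms that fix the end. Let $G$ be the Cartesian product $G_0\times\Z^2$, which has degree $12$. An edge of $G$ lies in a triangle if and only if it comes from $G_0$. Hence $\Gamma:=\Aut(G)=\Aut(G_0)\times\Aut(\Z^2)$. The weight $m(v,z)$ does not depend on $z$, and it halves when $v$ is replaced by a child.

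Fix a small $\delta>0$. Each vertex $(v,z)$ independently chooses one of its two children $(v',z)$ uniformly at random. The chosen edges partition $V$ into downward rays, and a.s.\ each ray has a top vertex. Mark each ray independently with probability $\delta$, using a coin attached to its top vertex. For $x$ on a marked ray, let $n(x)$ be its distance from the top along the ray.

Start from the configuration that consists of the edges of the marked rays and all edges with two unmarked endpoints. Then switch the state of each edge $e$ independently with probability $q_e$. Here $q_e=\delta$ if both endpoints are unmarked. Otherwise $q_e=2^{-1-n}$, where $n$ is the largest value of $n(x)$ over the marked endpoints $x$ of $e$. Call the result $\omega$.

This process is a factor of i.i.d., so it is invariant and ergodic. Given the rays and the marks, its law is a product measure with marginals in $(0,1)$. So it is insertion and deletion tolerant.

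A marked ray is light, and it is a cluster of $\omega$ with conditional probability at least $\prod_{n\ge0}(1-2^{-1-n})^{12}>0$. By ergodicity and Lemma \ref{lem:basic}(a), a.s.\ there are infinitely many infinite light clusters.

In a plane $\{v\}\times\Z^2$, the vertices are marked independently with probability $\delta$. The open edges of the plane with two unmarked endpoints thus form a $1$-dependent percolation on $\Z^2$ with marginal $(1-\delta)^3$. For small $\delta$, the Peierls argument shows that this percolation has a unique infinite cluster $K_v$, which contains any given vertex of the plane with probability at least $3/4$.

Let $v\sim v'$ in $G_0$. The set of $z$ with $(v,z)\in K_v$ and $(v',z)\in K_{v'}$ is stationary and ergodic under $\Z^2$, with density at least $1/2$. So it is infinite. Given the rays, the marks and the states of the edges inside planes, the edges from $(v,z)$ to $(v',z)$ for these $z$ are open independently with probability $1-\delta$. Hence a.s.\ all the sets $K_v$ lie in one cluster of $\omega$, and $\PP[x\leftrightarrow y]\ge1/2$ for all $x,y$.
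\end{proof}

In this example a unique heavy cluster coexists with infinite light clusters. So the theorem of \cite{HPS} that rules out such coexistence for Bernoulli percolation does not extend to processes that are merely insertion and deletion tolerant.

\subsection{Questions}
The example relies on insertion probabilities that are not bounded below.

\begin{question}
Let $\Gamma$ be quasi-transitive, and suppose that each edge is open with conditional probability at least $\delta>0$ given all other edges. Can heavy clusters and infinite light clusters coexist?
\end{question}

Our function $\psi$ is not explicit, because Lemmas \ref{lem:ends} and \ref{lem:open} are qualitative.

\begin{question}
For Bernoulli percolation with infinitely many heavy clusters, how fast can $\PP[C(x)\text{ and }C(y)\text{ are heavy},\ \psi<s]$ be made to decay as $s\to0$ in Theorem \ref{thm:poincare}?
\end{question}

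\end{document}
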